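\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}\beg\begin{document}

\title[Wave equation and Strichartz estimates]{Wave equation and Strichartz estimates on homogeneous spaces of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a simply connected homogeneous Riemannian manifold of nonpositive curvature without Euclidean factor. We prove global in time $L^q_tL^r_x$ estimates for the wave, Klein--Gordon and Schr\"odinger equations on $M$, for all $2<q\le\infty$ and $2<r<\infty$, with the regularity dictated by the local theory. In negative curvature $q=2$ is included. With an arbitrarily small loss of derivatives, the estimates also hold on every homogeneous Einstein manifold of negative scalar curvature. No spherical analysis is available on these spaces. We use instead a commutator estimate for the distinguished Laplacian of a solvable model, together with Mautner's phenomenon. As a corollary, small solutions of the semilinear equations are global for powers arbitrarily close to $1$. Examples of $ax+b$ type show that the convexity behind the proof cannot be dropped.
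\end{abstract}

\maketitle

\section{Introduction}

Let $S=N\rtimes A$ be a simply connected Lie group with a left-invariant Riemannian metric. We assume that its Lie algebra is the orthogonal sum $\fs=\fn\oplus\fa$ of a nonzero nilpotent ideal and a nonzero abelian subalgebra, and that:
\begin{itemize}
\item[(H1)] there is $H_0\in\fa$ with $\langle[H_0,X],X\rangle>0$ for all nonzero $X\in\fn$;
\item[(H2)] for each nonzero $Y\in\fa$, some eigenvalue of $\ad Y$ on $\fn$ has nonzero real part.
\end{itemize}
The $ax+b$ groups are the case where $\fa=\R H_0$ and $\ad H_0$ is the identity on $\fn$. Every manifold named in the abstract is isometric to such a group (Lemma \ref{models}).

Put $d=\dim S$, $\ell=\dim\fa$ and $\rho(a)=\frac12\operatorname{tr}\ad a$. In the coordinates $g=n\exp a$, the measure $dn\,da$ is right-invariant and the Riemannian volume is $dg=e^{-2\rho(a)}dn\,da$. Norms refer to $dg$ unless we say otherwise. If $X_j$ is an orthonormal basis of $\fn$, viewed as left-invariant vector fields, the distinguished Laplacian is
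$$L=-\Delta_a-\sum_jX_j^2\qquad\text{on }L^2(dn\,da).$$
It is related to the Laplace--Beltrami operator $\Delta$ by $e^{\rho}Le^{-\rho}=-\Delta-|\rho|^2$. We write
$$P=(-\Delta-|\rho|^2)^{1/2},\qquad P_\mu=(P^2+\mu^2)^{1/2}\quad(\mu\ge0),$$
and $\|f\|_{H^s}=\|(1-\Delta)^{s/2}f\|_2$. The ordinary wave equation corresponds to $\mu=|\rho|$, and the wave equation of $L$ to $\mu=0$.

Our goal is Theorem \ref{main}. For $2<q\le\infty$, $2<r<\infty$ and $\beta=\frac12-\frac1r$, it asserts that in nonpositive curvature
\begin{align}
\|e^{itP_\mu}f\|_{L^q(\R;L^r)}&\lesssim\|P_\mu f\|_{H^{s-1}},& s&=\max\Big\{d\beta-\frac1q,\ \frac{d+1}2\beta\Big\},\label{wave}\\
\|e^{it\Delta}f\|_{L^q(\R;L^r)}&\lesssim\|f\|_{H^{s}},& s&=\max\Big\{d\beta-\frac2q,\ \frac{d\beta}2-\frac1q\Big\}.\label{schr}
\end{align}
The right side of \eqref{wave} is at most $C\|f\|_{H^s}$. The two values of $s$ are those forced on a bounded time interval by the usual concentration and wave packet examples. So nothing is lost in passing to the whole time axis, and no admissibility condition links $q$ and $r$. In particular, \eqref{schr} holds with $f\in L^2$ whenever $2/q+d/r\ge d/2$.

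Our starting point is the paper of M\"uller and Thiele \cite{MT} on $ax+b$ groups; see also \cite{MV} for Damek--Ricci spaces. They found no decay of the kernels of $e^{it\sqrt L}$ in $L^\infty$ for large times, and expected Strichartz estimates to fail. Without a weight they do fail, for any $S$. Indeed, left translation by $\exp b$ commutes with $L$ and multiplies the norm of $e^{\theta\rho}v$ in $L^r(dn\,da)$ by $e^{(\theta+2/r)\rho(b)}$, so only the weight $e^{2\beta\rho}$ is compatible with $L^2$ data. With that weight, \eqref{wave} for $\mu=0$ gives
$$\|e^{2\beta\rho}e^{it\sqrt L}v\|_{L^q(\R;L^r(dn\,da))}\lesssim\|(1+L)^{s/2}v\|_{L^2(dn\,da)}.$$

Global estimates in such an enlarged range of exponents were obtained for real hyperbolic spaces in \cite{Ta,AP1,IS,AP2}, for Damek--Ricci spaces in \cite{APV1,APV2}, and for symmetric spaces of any rank in \cite{AMPVZ,AZ}. These works rest on explicit kernels or on the spherical transform. Another line of work, see \cite{BGH,HSTZ}, uses a prescribed geometry at infinity. A general homogeneous space of nonpositive curvature offers neither tool: it may have no rotational symmetry, and its curvature does not settle down at infinity. To our knowledge the global estimates were open for these spaces, even for the negatively curved ones classified by Heintze \cite{Hei}. We do not treat Euclidean factors. We also do not reach $q=2$ when $\ell\ge2$, a case known for the Schr\"odinger equation on symmetric spaces \cite{AMPVZ}.

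Several ideas are borrowed. The commutator in Section \ref{comm} is of Morawetz type \cite{Mo}, and Xavier \cite{Xa} used convex functions in this way to prove absolute continuity of spectra. The argument of Section \ref{decay} is Mautner's, as in \cite{HM}. Combining local smoothing with local Strichartz estimates goes back to \cite{ST}, and doing so on logarithmic time intervals to \cite{BGH}. What is new is the way these replace kernel formulas. A commutator adapted to the frequency in the centre of $N$ gives all the global estimates with a polynomial loss of derivatives. Mautner's phenomenon then makes interactions at distance more than $C\log\la$ in $\fa$ negligible at frequency $\la$, and this removes the loss.

Section \ref{geom} collects the geometry. Sections \ref{comm} and \ref{lossy} prove the estimates with loss, and Section \ref{decay} the decay of kernels. In Section \ref{loc} we obtain the sharp spectrally localized estimates. Section \ref{sob} contains the main theorem, the nonlinear application and the counterexamples.

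\section{Geometry of the groups}\label{geom}

By Lie's theorem, the moduli of the eigenvalues of $\Ad(n\exp a)$ on $\fn$ are the numbers $e^{\alpha(a)}$, where $\alpha$ runs through a finite set of linear forms on $\fa$. Condition (H2) says that
\begin{equation}\label{roots}
\max_\alpha|\alpha(a)|\ge c|a|.
\end{equation}
The map $g\mapsto a$ is $1$-Lipschitz. The curvature tensor and all its covariant derivatives are bounded. By homogeneity and interior elliptic regularity,
\begin{equation}\label{ell}
|u(g)|\lesssim\|u\|_{L^2(B(g,1))}+\|P^{2d}u\|_{L^2(B(g,1))}
\end{equation}
uniformly in $g$.

\begin{lemma}\label{models}
Each of the following is isometric to a group $S$ satisfying {\rm(H1)} and {\rm(H2)}:
\begin{enumerate}
\item[(a)] a simply connected homogeneous manifold of nonpositive curvature without Euclidean de Rham factor;
\item[(b)] a homogeneous Einstein manifold of negative scalar curvature.
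\end{enumerate}
If the curvature is negative, then $\ell=1$.
\end{lemma}

\begin{proof}
(a) By Azencott and Wilson \cite{AW}, the manifold is a simply connected solvable group with a left-invariant metric, and the orthogonal complement $\fa$ of $\fn=[\fs,\fs]$ is abelian. Moreover, as there is no Euclidean factor, there is $H_0\in\fa$ such that all eigenvalues of $\ad H_0$ on $\fn$ have positive real part.

Along the geodesic $\exp(tH_0)$, the right-invariant field of a nonzero $X\in\fn$ is a Jacobi field of length $|e^{-t\ad H_0}X|$. This function of $t$ is convex, positive, and tends to $0$ at $+\infty$. Its derivative at $0$ is therefore negative, which is (H1).

If $\ad Y$ has only imaginary eigenvalues, the same argument applies to $H_0+tY$ for every real $t$. Hence $\ad Y$ is skew. By Koszul's formula $Y$ is then a parallel field, so $Y=0$. This is (H2).

(b) The manifold is a simply connected solvable group with a left-invariant metric \cite{BL}, and $\fa=[\fs,\fs]^\perp$ is abelian \cite{La}. By \cite{Heb} the group can be chosen so that $\ad Y$ is symmetric and nonzero for all nonzero $Y\in\fa$, and so that one of these maps is positive definite on $\fn$.

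The last assertion holds because $A$ is a totally geodesic flat.
\end{proof}

In nonpositive curvature, let $\Theta(g,g')$ be the Jacobian of the Riemannian exponential map at $g$, taken at the preimage of $g'$. It is symmetric in $g$ and $g'$. All singular values of the differential of this map are at least $1$.

\begin{lemma}\label{theta}
If $S$ has nonpositive curvature, then $\Theta(g,g')\gtrsim e^{c\,\mathrm{dist}(g,g')}$.
\end{lemma}

\begin{proof}
It suffices to consider $\Theta(e,g)$ with $D=\mathrm{dist}(e,g)\ge1$. Let $g=n\exp a$ and $\Lambda=\max\|\Ad g^{\pm1}\|$. By \eqref{roots}, $|a|\lesssim\log\Lambda$, so $\|\Ad n\|\lesssim\Lambda^C$. As $\ad H_0$ is invertible on $\fn$, $\log n$ is a polynomial function of $\Ad(n)H_0-H_0$. Thus $|\log n|\lesssim\Lambda^C$. Conjugation by $\exp(-tH_0)$ with $t=C(1+\log\Lambda)$ brings $n$ into a fixed compact set. Therefore $D\lesssim1+\log\Lambda$.

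Since $\Theta(e,g)=\Theta(e,g^{-1})$, we may assume $\Lambda=\|\Ad g^{-1}\|$. Then some right-invariant field restricts, on the geodesic from $e$ to $g$, to a Jacobi field $J$ with $|J(0)|=1$, $|J'(0)|\lesssim1$ and $|J(D)|=\Lambda$. Let $J_1$ be the Jacobi field with $J_1(0)=J(0)$ and $J_1(D)=0$. By convexity $|J_1|\le1$ on $[0,D]$, and the Jacobi equation on $[0,1]$ gives $|J_1'(0)|\lesssim1$. The field $J-J_1$ vanishes at $0$ and shows that one singular value is $\gtrsim\Lambda/D$. The others are at least $1$.
\end{proof}

\section{A commutator estimate for the distinguished Laplacian}\label{comm}

In this section integrals and norms of $v$ refer to $dn\,da$, and $\nabla_\fn v=(X_jv)_j$.

\begin{lemma}\label{mor}
Let $K>0$, and let $f$ be a smooth real function on $\fa$ whose derivatives of orders $1$ to $4$ are bounded. For $E\in\R$ and $e^\rho v\in H^2$,
\begin{multline*}
\int\Big(2\nabla^2f(\nabla_av,\nabla_a\bar v)-\tfrac12(\Delta_a^2f)|v|^2+K|\nabla_\fn v|^2\Big)\\
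\le C\|(L-E)v\|\,\big(\|\nabla_av\|+\|(\Delta_af)v\|\big),
\end{multline*}
where $C$ depends on $f$ and $K$ only through $\sup|\nabla f|$ and $K$.
\end{lemma}

\begin{proof}
By density we may take $v\in C_c^\infty$. Put $h=f-K'\langle H_0,\cdot\rangle$ and $\mathcal A=2\nabla h\cdot\nabla_a+\Delta_af$. This operator is skew-symmetric, so $\Re\langle Ev,\mathcal Av\rangle=0$. Integration by parts in $a$ shows that $\Re\langle-\Delta_av,\mathcal Av\rangle$ is the integral of the first two terms.

The $X_j$ are skew-symmetric and commute with functions of $a$. Hence
\begin{align*}
\Re\Big\langle-\sum_jX_j^2v,\mathcal Av\Big\rangle&=\sum_j\Re\langle X_jv,[X_j,\mathcal A]v\rangle\\
&=-2\Re\int\sum_{j,k}\langle[\nabla h,X_j],X_k\rangle\,X_jv\,\overline{X_kv}.
\end{align*}
By (H1) this is at least $K\|\nabla_\fn v\|^2$ if $K'$ is large. Now apply the Cauchy--Schwarz inequality to $\Re\langle(L-E)v,\mathcal Av\rangle$.
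\end{proof}

Let $\fz$ be a minimal nonzero $\ad\fa$-invariant subspace of the centre of $\fn$, and $Z=\exp\fz$. For a suitable Euclidean norm on $\fz$, the map $e^{\ad a}$ is $e^{\gamma(a)}$ times an isometry, where $\gamma$ is linear and $\gamma(H_0)>0$.

For $k\in\mathbb Z$, let $\Pi_k$ be the orthogonal projection onto the functions whose Fourier transform along the cosets $Zg$ is supported in $e^{-k-1}<|\zeta|\le e^{-k}$. It is a function of the left translations by $Z$. So it commutes with left-invariant vector fields, with $P$, and with functions of $a$. The left-invariant field of $X\in\fz$ is the right-invariant field of $e^{\ad a}X$. By Plancherel's theorem,
\begin{equation}\label{wall}
\int e^{2(\gamma(a)-k)}|v|^2\lesssim\|\nabla_\fn v\|^2\qquad\text{if }v=\Pi_kv.
\end{equation}
For $0<\delta<1$ we define
$$W=\sum_ke^{\delta(\gamma(a)-k)}\Pi_k,$$
and we write $\chi_{b,R}$ for the indicator function of $\{|a-b|\le R\}$.

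\begin{proposition}\label{clusters}
Let $J=[\tau,\tau+\ve]$ with $\tau\ge0$ and $0<\ve\le1$. Then, for the operator norm on $L^2$:
\begin{enumerate}
\item[(a)] $\|W\one_J(P)\|^2\lesssim_\delta(\tau+\ve)^2\ve$;
\item[(b)] $\|\chi_{b,R}\one_J(P)\|^2\lesssim R\ve$ for all $b\in\fa$, $R\ge1$ and $\tau\ge\tau_0$, where $\tau_0$ depends only on $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We conjugate by $e^\rho$ and consider $v=\one_J(\sqrt L)v$. Then
$$\|(L-\tau^2)v\|\le2\ve(\tau+\ve)\|v\|,\qquad\|\nabla v\|\le(\tau+\ve)\|v\|.$$
We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

(a) By orthogonality we may assume $v=\Pi_kv$. Put $x=\gamma(a)-k$, and let $\partial_x$ be the derivative in the direction $\nabla\gamma/|\gamma|^2$. Let $\omega=e^{-\delta\eta(x)}$, where $\eta$ is smooth and $\eta(x)=|x|$ for $|x|\ge1$. We apply Lemma \ref{mor} to $f=F(x)$ with $F''=\omega$, noting that $F'$ is bounded. The first two terms give
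$$\frac{|\gamma|^4}2\int\big(4\omega|\partial_xv|^2-\omega''|v|^2\big)=\frac{|\gamma|^4}2\int\big(4|\partial_x(\omega^{1/2}v)|^2-\delta\eta''\omega|v|^2\big).$$
Since $\eta''$ is supported in $[-1,1]$, the last term is absorbed by \eqref{wall} if $K$ is large.

We use twice the one-dimensional Hardy inequality
$$\int\langle x\rangle^{-2}|w|^2dx\lesssim\int|w'|^2dx+\int_{-1}^1|w|^2dx.$$
With $w=v$ and \eqref{wall}, it gives $\|(\Delta_af)v\|\lesssim\|\nabla v\|$. With $w=\omega^{1/2}v$, it then gives
$$\int\big(\langle x\rangle^{-2}\omega+e^{2x}\big)|v|^2\lesssim\ve(\tau+\ve)^2\|v\|^2.$$
The weight on the left dominates $e^{2\delta x}$.

(b) Take $f=R\langle(a-b)/R\rangle$ and $\omega=\langle(a-b)/R\rangle^{-3}$. Then $|\nabla f|\le1$, $|\Delta_af|\lesssim1$, $\nabla^2f\ge R^{-1}\omega I$ and $|\Delta_a^2f|\lesssim R^{-3}\omega$. For $\tau\ge1$, Lemma \ref{mor} yields
$$\int\omega|\nabla v|^2\lesssim R\ve\tau^2\|v\|^2+R^{-2}\int\omega|v|^2.$$
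On the other hand,
$$\int\omega|\nabla v|^2-\frac12\int(\Delta_a\omega)|v|^2=\Re\langle Lv,\omega v\rangle\ge\tau^2\int\omega|v|^2-4\ve\tau\|v\|^2,$$
and $|\Delta_a\omega|\lesssim\omega$. For large $\tau$ it follows that $\int\omega|v|^2\lesssim R\ve\|v\|^2$.
\end{proof}

\section{Global estimates with a loss of derivatives}\label{lossy}

Fix $2<r<\infty$ and take $\delta=\beta/2$ in the definition of $W$. Put
$$\|u\|_{(r)}=\Big(\int\|u\|_{L^2(B(g,1))}^r\,dg\Big)^{1/r},\qquad u^{(j)}=\sum_k\one_{\{k\le\gamma(a)<k+1\}}\Pi_{k+j}u,$$
so that $u=\sum_{j\in\mathbb Z}u^{(j)}$.

\begin{lemma}\label{bern}
We have $\|u^{(j)}\|_{(r)}\lesssim e^{-\beta|j|/2}\|Wu\|_2$.
\end{lemma}

\begin{proof}
The definition of $W$ gives $\|u^{(j)}\|_2\lesssim e^{\delta j}\|Wu\|_2$. Also, for any $w$,
\begin{equation}\label{amal}
\|w\|_{(r)}\lesssim\|w\|_2^{2/r}\,\sup_g\|w\|_{L^2(B(g,1))}^{1-2/r}.
\end{equation}
This settles $j\le0$.

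Let $j>0$, and consider a coset $Zg$ on which $k\le\gamma(a)<k+1$. If $g$ and $zg$ lie in the same unit ball, then $g^{-1}zg$ lies in a fixed compact subset of $Z$, so $|\log z|\lesssim e^k$. Thus a unit ball meets the coset in a set of measure $O(e^{k\dim\fz})$. By Bernstein's inequality,
$$\sup_{Zg}|u^{(j)}|^2\lesssim e^{-(k+j)\dim\fz}\int_Z|u^{(j)}(zg)|^2dz.$$
Integrating over the cosets, we get $\|u^{(j)}\|_{L^2(B)}^2\lesssim e^{-j}\|u^{(j)}\|_2^2$ for every unit ball $B$. By \eqref{amal}, $\|u^{(j)}\|_{(r)}\lesssim e^{-\beta j}\|u^{(j)}\|_2$.
\end{proof}

We recall Kato's smoothing theorem \cite[Theorem XIII.25]{RS}. If $\mathcal H$ is self-adjoint, $V$ is bounded, and $\|V\one_J(\mathcal H)\|^2\le M^2|J|$ for all bounded intervals $J$, then
\begin{equation}\label{kato}
\int_\R\|Ve^{it\mathcal H}f\|^2dt\le2\pi M^2\|f\|^2.
\end{equation}

\begin{proposition}\label{loss}
Let $\varphi$ be a $C^1$ function on $(0,\infty)$ with $\varphi'>0$. Let $m$ be a bounded Borel function with compact support in $[0,\infty)$, and put
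$$M=\sup_{\tau>0}\ \tau(1+\tau)^{2d}\,|m(\tau)|\,\varphi'(\tau)^{-1/2}.$$
Then $u(t)=e^{it\varphi(P)}m(P)f$ satisfies
$$\|u\|_{L^2(\R;L^r)}\lesssim\|Wu\|_{L^2(\R;L^2)}+\|WP^{2d}u\|_{L^2(\R;L^2)}\lesssim M\|f\|_2.$$
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{ell} and Lemma \ref{bern}. By Proposition \ref{clusters}(a), $P$ has no kernel, and the operator-valued measure $J\mapsto W\one_J(P)W^*$ is dominated by $C\tau^2d\tau$. So for $V=Wm(P)$ and $V=WP^{2d}m(P)$,
$$\|V\one_J(\varphi(P))\|^2\lesssim\int_{\varphi^{-1}(J)}\tau^2(1+\tau)^{4d}|m(\tau)|^2d\tau\le M^2|J|.$$
Now apply \eqref{kato}.
\end{proof}

\section{Decay of convolution kernels}\label{decay}

The next estimate uses no smoothness of the multiplier. It is therefore uniform in time when applied to a propagator.

\begin{lemma}\label{maut}
Let $\la\ge1$, and let $F$ be a Borel function supported in $[0,\la]$ with $|F|\le1$. The integral kernel of $F(P)$ satisfies
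$$|K(n\exp a,\,n'\exp a')|\lesssim\la^Ce^{-c|a-a'|},$$
where the constants depend only on $S$.
\end{lemma}

\begin{proof}
We have $K(hg,hg')=K(g,g')$. By the Sobolev inequalities,
$$\|K(g,\cdot)\|_{H^d}+\sup|\nabla K|\lesssim\la^C.$$
It suffices to estimate $K(g,e)$ for $g=n\exp a$. Passing to the adjoint replaces $g$ by $g^{-1}$. So by \eqref{roots} we may assume that $\alpha(a)\ge c|a|$ for some $\alpha$. Then $\Ad g^{-1}$ has an eigenvalue on $\fn$ of modulus at most $\ve=e^{-c|a|}$. Hence there is a unit vector $X\in\fn$ with $|\Ad(g^{-1})X|\le\ve$. For every integer $k\ge1$,
$$K(g,\exp(-kX))=K\big(g\exp(k\Ad(g^{-1})X),e\big)=K(g,e)+O(\la^Ck\ve).$$
The map $\exp:\fn\to S$ is proper and injective, so the points $\exp(-kX)$ are separated, uniformly in $X$. Therefore
$$\sum_k|K(g,\exp(-kX))|^2\lesssim\|K(g,\cdot)\|_{H^d}^2.$$
Averaging over $1\le k\le k_0$ gives $|K(g,e)|\lesssim\la^C(k_0^{-1/2}+k_0\ve)$. Choose $k_0\sim\ve^{-2/3}$.
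\end{proof}

\section{Spectrally localized estimates for the propagators}\label{loc}

Let $\psi\in C_c^\infty(0,\infty)$ be real, and let $\la$ be large. We consider
$$U(t)=e^{it\varphi(P)}\psi(P/\la)$$
in two cases:
$$\text{(W)}\quad\varphi(\tau)=\sqrt{\tau^2+\mu^2},\quad\kappa=\tfrac{d-1}2;\qquad\quad\text{(S)}\quad\varphi(\tau)=\tau^2/\la,\quad\kappa=\tfrac d2.$$
In both, $\varphi'\sim1$ and $\varphi^{(k)}=O(\la^{1-k})$ for $\tau\sim\la$. Let $c_0>0$ be a small constant. Put $T=c_0\log\la$ if the curvature is nonpositive, and $T=c_0$ otherwise. Finally let
$$\sigma=\max\{d\beta-1/q,\ (d-\kappa)\beta\}>0.$$

\begin{theorem}\label{freq}
Let $2<r<\infty$ and $2<q\le\infty$. If $\ell=1$, we also allow $q=2$. Then
$$\|U(t)f\|_{L^q(\R;L^r)}\lesssim\la^\sigma\Big(\frac{\log\la}T\Big)^{1/2}\|f\|_2.$$
\end{theorem}

We first prove the estimate on bounded sets of $t$, then on bounded sets of $a$.

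For $|t|\le2T$, write $U(t)=F(\sqrt{-\Delta})$ with $F$ even. Integration by parts shows that
$$|\partial_s^k\hat F(s)|\lesssim_{k,\nu}\la^{k+1}(\la|s|)^{-\nu}\qquad\text{for }|s|\ge C_1T\text{ and all }k,\nu.$$
Cutting off $\hat F$ smoothly, we get for each $D\ge2C_1T$ a decomposition into even functions
\begin{equation}\label{split}
\begin{gathered}
F=F^D+F_D,\qquad\operatorname{supp}\widehat{F^D}\subset(-D,D),\\
|\partial_\tau^kF_D(\tau)|\lesssim_{k,\nu}(\la D)^{-\nu}(1+|\tau|)^{-\nu}.
\end{gathered}
\end{equation}
By finite propagation speed, the kernel of $F^D(\sqrt{-\Delta})$ vanishes at distance $\ge D$. By the Sobolev inequalities, $F_D(\sqrt{-\Delta})$ has norm $O((\la D)^{-\nu})$ from $L^1$ to $L^\infty$ and from $L^2$ to $L^r$.

\begin{lemma}\label{local}
For $|t|\le2T$ we have $\|U(t)\|_{L^1\to L^\infty}\lesssim\la^d(1+\la|t|)^{-\kappa}e^{-c|t|}$. Consequently, for $2\le q\le\infty$ and $2<r<\infty$,
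\begin{equation}\label{locstr}
\|U(t)f\|_{L^q([-T,T];L^r)}\lesssim\la^\sigma\|f\|_2.
\end{equation}
\end{lemma}

\begin{proof}
We use the Hadamard parametrix with B\'erard's bounds \cite{Be,So}. Their proof requires only that the curvature and its covariant derivatives be bounded. In nonpositive curvature it gives, for a fixed large $\nu_0$ and $y=\mathrm{dist}(g,g')$,
$$\cos(s\sqrt{-\Delta})(g,g')=\sum_{\nu=0}^{\nu_0}u_\nu(g,g')E_\nu(s,y)+O(e^{C|s|}).$$
Here $u_0=\Theta^{-1/2}$ and $|u_\nu|\lesssim e^{Cy}$, and $E_\nu(s,\cdot)$ is the radial kernel on $\R^d$ of the multiplier $(\tau^{-1}\partial_\tau)^\nu\cos(s\tau)$, $\tau=|\xi|$. Without a curvature assumption, the same expansion holds with bounded $u_\nu$ for $|s|$ below a fixed constant. This is all we need when $T=c_0$.

Insert the expansion into $F^D(\sqrt{-\Delta})$ with $D=2C_1T$, and take $c_0$ so small that $e^{CD}\lesssim\la^{1/10}$. By \eqref{split}, up to negligible errors, the $\nu$-th term is $u_\nu$ times the Euclidean kernel of $(\tau^{-1}\partial_\tau)^\nu F$, restricted to $y\le D$. By stationary phase this Euclidean kernel is
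$$O\Big(\Big(\frac{1+|t|}\la\Big)^\nu\la^d(1+\la|t|)^{-\kappa}\Big).$$
The terms with $\nu\ge1$ therefore gain a factor $\la^{-1/2}$, which is $\lesssim e^{-c|t|}$.

The term $\nu=0$ gains $e^{-c|t|}$ from Lemma \ref{theta} if $y\ge c'|t|$. If $y\le c'|t|$ with $c'$ small, its phase is non-stationary and it is $O(\la^d(1+\la|t|)^{-k})$ for every $k$. When $T=c_0$, the factor $e^{-c|t|}$ is immaterial.

Finally, $\|\hat F\|_1\lesssim(\|F\|_2\|F'\|_2)^{1/2}\lesssim(\la T)^{1/2}$. So the remainder contributes $O(\la^{7/10})$. This is smaller than the claimed bound, as $d-\kappa\ge1$ and $c$ may be taken small.

Now apply the dispersive bound with $\psi^2$ in place of $\psi$. If $1/q\le\kappa\beta$, then \eqref{locstr} is the theorem of Keel and Tao \cite{KT}, after rescaling. If $1/q>\kappa\beta$, interpolation with $L^2$ gives
$$\|U(t)U(t')^*\|_{L^{r'}\to L^r}\lesssim\la^{2(d-\kappa)\beta}|t-t'|^{-2\kappa\beta}e^{-2c\beta|t-t'|}.$$
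The right side is in $L^{q/2}$ as a function of $t-t'$. Young's inequality and the $TT^*$ argument finish the proof.
\end{proof}

\begin{lemma}\label{near}
For $2\le q\le\infty$, $2<r<\infty$, $b\in\fa$ and $R\ge\max(1,T)$,
$$\|\chi_{b,R}U(t)f\|_{L^q(\R;L^r)}\lesssim\la^\sigma(R/T)^{1/2}\|f\|_2.$$
\end{lemma}

\begin{proof}
Define $\tilde U$ like $U$, with a cutoff equal to $1$ on the support of $\psi$. Let $I$ be an interval of length $T$ and $t_0\in I$. Then $U(t)f=\tilde U(t-t_0)w$, where $w=U(t_0)f$.

Put $\chi_k=\chi_{b,2^kC_2R}$ with $C_2$ large, and write $w=\chi_0w+\sum_{k\ge1}(\chi_k-\chi_{k-1})w$. We estimate the first term by \eqref{locstr}. For the $k$-th term we use \eqref{split} with $D=2^{k-2}C_2R$. Only $F_D$ contributes after multiplication by $\chi_{b,R}$. This gives
$$\|\chi_{b,R}Uf\|_{L^q(I;L^r)}^2\lesssim\la^{2\sigma}\sum_{k\ge0}4^{-k}\|\chi_kU(t_0)f\|_2^2.$$
Average over $t_0\in I$, and sum over a partition of $\R$ into such intervals. Since $q\ge2$,
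$$\|\chi_{b,R}Uf\|_{L^q(\R;L^r)}^2\lesssim\la^{2\sigma}T^{-1}\sum_{k\ge0}4^{-k}\int_\R\|\chi_kU(t)f\|_2^2\,dt.$$
By Proposition \ref{clusters}(b) and \eqref{kato}, the last integral is $\lesssim2^kR\|f\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{freq}]
Let $R=\lceil C_*\log\la\rceil$, with $C_*$ large, depending on $q$ and $r$. No other exponent $C$ below depends on $C_*$.

Assume first that $q>2$. It suffices to estimate
$$\mathcal TG(t)=\int U(t)U(t')^*G(t')\,dt'$$
from $L^{q'}L^{r'}$ to $L^qL^r$. With $|B_R|$ the volume of a ball of radius $R$ in $\fa$, put
$$\mathcal T_0=|B_R|^{-1}\int_\fa\chi_{b,R}\,\mathcal T\,\chi_{b,2R}\,db,\qquad\mathcal T_1=\mathcal T-\mathcal T_0.$$
For any exponents $q,r\ge2$, Minkowski's inequality gives
$$\int_\fa\|\chi_{b,2R}G\|^2_{L^{q'}L^{r'}}db\le|B_{2R}|\,\|G\|^2_{L^{q'}L^{r'}}.$$
By duality and the Cauchy--Schwarz inequality in $b$, it follows that
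\begin{equation}\label{T0}
\|\mathcal T_0\|_{L^{q'}L^{r'}\to L^qL^r}\lesssim\sup_b\|\chi_{b,2R}U\|^2_{L^2\to L^qL^r}.
\end{equation}
By Lemma \ref{near}, $\mathcal T_0$ satisfies the required bound.

For $\mathcal T_1$ we have two estimates. First, Proposition \ref{loss} shows that $U:L^2\to L^2L^{r_1}$ has norm $O(\la^C)$ for every $2<r_1<\infty$. With \eqref{T0} this gives
$$\|\mathcal T_1\|_{L^2L^{r_1'}\to L^2L^{r_1}}\lesssim\la^C.$$
Second, the kernel of $\mathcal T_1$ is that of $\mathcal T$ times a function with values in $[0,1]$ which vanishes for $|a-a'|\le R$. Lemma \ref{maut} gives
$$\|\mathcal T_1\|_{L^1L^1\to L^\infty L^\infty}\lesssim\la^Ce^{-cR}.$$
Choose $\theta>0$ so small that $q_1=2/(1-\theta)\le q$ and $r_1=(1-\theta)r>2$. By interpolation, $\mathcal T_1$ maps $L^{q_1'}L^{r'}$ to $L^{q_1}L^r$ with norm $O(\la^Ce^{-c\theta R})$.

The kernel of $\mathcal T_1$ is a function of $t-t'$ whose Fourier transform is supported in $[-C\la,C\la]$. By Young's inequality in $t$ and $t'$, we may thus replace $q_1$ by $q$ at the cost of a power of $\la$. For large $C_*$ the resulting norm is $O(1)$.

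Now let $\ell=1$ and $q=2$, and put $u=Uf$. Define
$$\Omega_j=\{jR\le\gamma(a)<(j+1)R\},\qquad Q_j=\sum_{(j-1)R\le k<(j+2)R}\Pi_k.$$
Since $r\ge2$, we have $\|u\|_{L^2L^r}^2\le\sum_j\|\one_{\Omega_j}u\|^2_{L^2L^r}$. On $\Omega_j$ we write $u=UQ_jf+(1-Q_j)u$. As $\ell=1$, the set $\Omega_j$ is given by $a$ in an interval of length $O(R)$. Lemma \ref{near} yields
$$\sum_j\|\one_{\Omega_j}UQ_jf\|^2_{L^2L^r}\lesssim\la^{2\sigma}\frac RT\sum_j\|Q_jf\|_2^2\lesssim\la^{2\sigma}\frac RT\|f\|_2^2.$$
Let $\Omega_j^+$ be a slab of the same form, enlarged by a constant so that it contains all unit balls centred in $\Omega_j$. For $i=0,2d$, the function $w=\one_{\Omega_j^+}(1-Q_j)P^iu$ has $w^{(k)}=0$ unless $|k|\ge R-C$. By \eqref{ell} and Lemma \ref{bern},
$$\|\one_{\Omega_j}(1-Q_j)u\|_r\lesssim e^{-\beta R/2}\sum_{i=0,2d}\|\one_{\Omega_j^+}WP^iu\|_2.$$
The sets $\Omega_j^+$ have bounded overlap. So by Proposition \ref{loss} these terms contribute $O(\la^Ce^{-\beta R/2}\|f\|_2)$, which is acceptable for large $C_*$.
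\end{proof}

\section{Strichartz estimates in terms of Sobolev norms}\label{sob}

\begin{theorem}\label{main}
Let $S$ satisfy {\rm(H1)} and {\rm(H2)}, and let $\mu\ge0$, $2<r<\infty$ and $2<q\le\infty$. If $\ell=1$, we also allow $q=2$.
\begin{enumerate}
\item[(a)] If $S$ has nonpositive curvature, then \eqref{wave} and \eqref{schr} hold.
\item[(b)] In general, they hold with $s$ replaced by any larger number.
\end{enumerate}
In particular, {\rm(a)} applies to every simply connected homogeneous manifold of nonpositive curvature without Euclidean factor, and {\rm(b)} to every homogeneous Einstein manifold of negative scalar curvature.
\end{theorem}

\begin{proof}
Let $V(t)$ be $e^{itP_\mu}$ or $e^{it\Delta}$, and fix a large $\la_0$. We treat low and high frequencies separately.

Suppose that $f=\one_{[0,\la_0]}(P)f$. For the Schr\"odinger group, apply Proposition \ref{loss} with $\varphi(\tau)=\tau^2$ and $m=\one_{[0,\la_0]}$. For the wave group, apply it to $P_\mu f$ with $\varphi(\tau)=\sqrt{\tau^2+\mu^2}$ and $m=\one_{[\ve,\la_0]}/\varphi$. Here $M\lesssim\sup(\tau/\varphi(\tau))^{1/2}\le1$ uniformly in $\ve$, and we let $\ve\to0$. This proves both estimates for $q=2$. Since $V(t)f$ has bounded frequency in $t$, they follow for all $q\ge2$.

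Suppose next that $f=\sum_{j\ge0}f_j$ is a finite sum, where $f_j=\one_{[\la_j,2\la_j)}(P)f$ and $\la_j=2^j\la_0$. In case (W) we have $\sigma=s$. In case (S), rescaling time by $\la$ replaces $\sigma$ by $\sigma-1/q=s$. So Theorem \ref{freq}, with $\psi=1$ on $[1,2]$, gives
$$\|Vf_j\|_{L^qL^r}\lesssim\la_j^s\|f_j\|_2.$$
In case (b), the factor $(\log\la_j)^{1/2}$ is absorbed by increasing $s$.

Put $\Psi(y)=ye^{-y}$. Since $-\Delta\ge|\rho|^2>0$, the Littlewood--Paley inequality for symmetric diffusion semigroups \cite{St} gives
$$\|u\|_r\lesssim\Big\|\Big(\int_0^\infty|\Psi(-y\Delta)u|^2\frac{dy}y\Big)^{1/2}\Big\|_r.$$
By Minkowski's inequality and the estimate for each frequency,
\begin{align*}
\|Vf\|_{L^qL^r}^2&\lesssim\int_0^\infty\Big(\sum_j\min\{y\la_j^2,(y\la_j^2)^{-1}\}\,\la_j^s\|f_j\|_2\Big)^2\frac{dy}y\\
&\lesssim\sum_j\la_j^{2s}\|f_j\|_2^2.
\end{align*}
The last assertion of the theorem is Lemma \ref{models}.
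\end{proof}

On $\R^d$, small solutions of the semilinear wave equation can blow up when the power is close to $1$, and those of the Schr\"odinger equation need not scatter. Neither happens here. Let $\mathcal N(0)=0$ and $|\mathcal N(z)-\mathcal N(w)|\lesssim(|z|+|w|)^{p-1}|z-w|$.

\begin{corollary}
Let $S$ be as in Theorem \ref{main}(a).
\begin{enumerate}
\item[(a)] If $1<p\le1+4/d$ and $\|u(0)\|_2$ is small, then $i\partial_tu+\Delta u=\mathcal N(u)$ has a global solution $u\in L^{p+1}(\R\times S)$, which scatters in $L^2$.
\item[(b)] If $1<p\le1+4/(d-1)$ and $\|P_\mu^{1/2}u(0)\|_2+\|P_\mu^{-1/2}\partial_tu(0)\|_2$ is small, then $\partial_t^2u+P_\mu^2u=\mathcal N(u)$ has a global solution $u\in L^{p+1}(\R\times S)$.
\end{enumerate}
Without the curvature assumption, the same holds for $p$ strictly below these bounds.
\end{corollary}

\begin{proof}
Take $q=r=p+1$. Then $s\le0$ in \eqref{schr} and $s\le1/2$ in \eqref{wave}, with strict inequality if $p$ is below the stated bound. Thus $e^{it\Delta}$ and $e^{itP_\mu}P_\mu^{-1/2}$ map $L^2$ to $L^q(\R\times S)$. By $TT^*$ and the Christ--Kiselev lemma \cite{CK}, the Duhamel operators map $L^{q'}(\R\times S)$ to $L^q(\R\times S)$. Since $pq'=q$, the integral equations are contractions on a small ball of $L^q(\R\times S)$. In (a), the dual estimate shows that $\int e^{-it\Delta}\mathcal N(u)\,dt$ converges in $L^2$, which is scattering.
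\end{proof}

Finally we show that (H1) is essentially necessary for groups of $ax+b$ type. Let $S=\R^{d-1}\rtimes\R$, where $x\in\R$ acts by $e^{xD}$ and the standard basis is orthonormal. Assume $\operatorname{tr}D>0$. Theorem \ref{main} applies if $D+D^T$ is positive definite.

\begin{proposition}
If $D+D^T$ has a negative eigenvalue and $1/q>(d-1)\beta$, then \eqref{wave} and \eqref{schr} fail for every $s$.
\end{proposition}

\begin{proof}
On functions $e^{i\xi\cdot y}w(x)$, the operator $L$ acts as $-\partial_x^2+V_\xi(x)$, where $V_\xi(x)=|e^{xD^T}\xi|^2$. For $\xi$ outside a proper subspace, $V_\xi(x)\to\infty$ as $x\to+\infty$. So we can choose $\xi$ and $x_1>0$ with $V_\xi'(0)<0$ and $V_\xi(x_1)>V_\xi(0)$. On $[0,x_1]$ the potential then has a well.

Let $w_\la$ be the normalized Dirichlet ground state of $-\partial_x^2+\la^2V_\xi$ on this interval, with eigenvalue $E\sim\la^2$. By Agmon's estimate, $w_\la$ and $w_\la'$ are $O(e^{-c\la})$ near the endpoints. Let $\chi$ be a cutoff removing small neighbourhoods of the endpoints, and let $\phi$ be a bump function on $\R^{d-1}$. For $\Lambda=\la^k$ put
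$$f=e^{\rho}\,\chi(x)\,w_\la(x)\,e^{i\la\xi\cdot y}\,\phi(y/\Lambda).$$
Then $\|(P^2-E)f\|_2\lesssim(\la/\Lambda)\|f\|_2$. So either group $V(t)$ satisfies $|\langle V(t)f,f\rangle|\ge\frac12\|f\|_2^2$ for $|t|\le c\Lambda/\la$. The support of $f$ has volume $O(\Lambda^{d-1})$, hence $\|f\|_{r'}\lesssim\Lambda^{(d-1)\beta}\|f\|_2$. Therefore
$$\|Vf\|_{L^qL^r}\gtrsim(\Lambda/\la)^{1/q}\Lambda^{-(d-1)\beta}\|f\|_2.$$
On the other hand $\|f\|_{H^s}\lesssim\la^{C}\|f\|_2$, with $C$ independent of $k$. Take $k$ large and let $\la\to\infty$.
\end{proof}

The matrix $D=\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ is an example. The same group also carries left-invariant metrics of negative curvature \cite{Hei}, and all its left-invariant metrics are bi-Lipschitz equivalent. Thus Theorem \ref{main} is not a consequence of a spectral gap, or of hyperbolicity in the large.

\end{document}
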